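\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Nm}[1]{\left\|#1\right\|}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Linearized non-divergence and Pell's equation]{Linearized non-divergence on finite sets and the size of the fundamental solution of Pell's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

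\begin{abstract}
The fundamental solution $\eps_D$ of Pell's equation $x^2-Dy^2=1$ is expected to exceed any fixed power of $D$ for almost all $D$. This follows from a conjecture of Hooley, and was known for exponents below $3$. We prove it for every exponent, with a power saving in the number of exceptions, and obtain $\log\eps_D\geq(\log D)^{3/2-o(1)}$ for almost all $D$. As a consequence, the classical upper bound for the average class number of indefinite binary quadratic forms is improved by a power of the logarithm. The question is treated as one of non-divergence in the space of lattices. It is reduced to a linear inequality, resembling that of Richard and Shah, in which the vector is allowed to vary with the point.
\end{abstract}

\maketitle

\section{Introduction}

The units of a real quadratic order govern the lengths of closed geodesics on the modular surface, so questions about their size can be asked in dynamical terms. For a positive non-square integer $D$, let $\eps_D=x+y\sqrt D$ be given by the least solution in positive integers of
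\[
x^2-Dy^2=1.
\]
The closed geodesic attached to the form $x^2-Dy^2$ rises high into the cusp, and must return there after a time comparable to $\log\eps_D$. It is believed that $\log\eps_D$ is usually of size $D^{1/2+o(1)}$. The lower bounds known for almost all $D$, however, improve the trivial bound $\log\eps_D\geq\frac12\log D$ only by a constant factor.

In \cite{Hooley}, Hooley conjectured that for each fixed $A>1/2$ the number of $D\leq X$ with $\eps_D\leq D^A$ is asymptotic to a constant times $X^{1/2}(\log X)^2$, and he proved this for $A\leq 1$. Lower bounds for this number beyond $A=1$ were obtained by Fouvry \cite{Fouvry}, Bourgain \cite{Bourgain} and Xi \cite{Xi}. In the other direction, even the bound $o(X)$ has been available only for small $A$. It is due to Hooley for $A<3/2$, to Fouvry and Jouve \cite{FJ} for $A<7/4$, and to Reuss \cite{Reuss}, by the determinant method, for $A<3$. The last is the strongest result of this kind that we know of. Much larger units are known along sparse sequences: Yamamoto \cite{Yamamoto} found infinitely many $D$ with $\log\eps_D\gg(\log D)^3$.

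In this article we obtain the bound $o(X)$ for every $A$, by showing that most of the geodesics in question stay away from the deep part of the cusp for a long time. Non-divergence theorems, such as those of Eskin, Mozes and Shah \cite{EMS} and of Kleinbock and Margulis \cite{KM}, rest on a linear statement: a vector cannot be contracted at all points of a set $\Omega$ at once. Richard and Shah \cite{RS} proved such a statement for reductive groups, by a method which is effective and allows $\Omega$ to be finite. We prove a similar statement for sets of integers. Our steps are the following: (1) prove a linear inequality on a finite set $\Omega$, with a different integral vector at each point; (2) write $D$ in base $\omega$, keep the digits and vary the base, so that $D$ is placed on a polynomial curve of large degree with small coefficients; (3) deduce that a generic curve of this kind carries very few exceptional $D$, and average over the curves.

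\subsection{Terminological conventions}\label{conventions}
The letter $D$ always denotes a positive integer which is not a square. A property holds for \emph{almost all} $D$ if it fails for only $o(X)$ values $D\leq X$. We write $\Nm{-}$ for the standard euclidean or hermitian norm. The degree of the zero polynomial is $-\infty$. The constants implied by $\ll$ and $O$ are absolute.

\subsection{Statements of the main results}
Our main result is the following. No attempt has been made to optimize the numerical constants.

\begin{theorem}[Scarcity of small solutions]\label{pell}
Let $X\geq1$ and $A\geq 1$ be real numbers, and put $K=10^6A^2$. Then
\[
\#\{D\leq X:\eps_D\leq X^A\}\leq K^4X^{1-1/K}.
\]
In particular, for every $A$ one has $\eps_D>D^A$ for almost all $D$.
\end{theorem}

It is a special case of a result on the rational approximations to $\sqrt D$.

\begin{theorem}[Non-divergence for square roots]\label{roots}
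Let $H\geq1$, $A\geq1$ and $0<\delta\leq1$ be real numbers, and put $K=15000A^2/\delta^2$. Let $\cE$ be the set of $D\leq H^2$ for which there are integers $p,q$ with
\begin{equation}\label{approx}
1\leq q\leq H^A\quad\text{and}\quad q\,|q\sqrt D-p|\leq H^{-\delta}.
\end{equation}
Then $\#\cE\leq K^4H^{2-1/K}$.
\end{theorem}

Both theorems come from the next inequality.

\begin{theorem}[Linearized non-divergence with a moving vector]\label{linear}
Let $N\geq2$, let $M=(M_1,\dots,M_N)\in\Z[t]^N$, and let $b_1,\dots,b_N$ be positive integers with sum $b$. Put $y_\omega=\diag(\omega^{-b_1},\dots,\omega^{-b_N})$. Assume that
\begin{enumerate}
\item[$(*)$] the equation $\sum_i M_iu_i=0$ has no nonzero solution in polynomials $u_i\in\Q[t]$ with $\deg u_i<b_i$.
\end{enumerate}
Suppose we are given
\begin{enumerate}
\item[(i)] a number $C\geq1$ such that $\Nm{M(z)}\leq C$ for all complex $z$ with $|z|=1$,
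\item[(ii)] a set $\Omega$ of $m$ integers, each at least $2$, where $1\leq m\leq\min_ib_i$,
\item[(iii)] for each $\omega\in\Omega$, a nonzero vector $v_\omega\in\Z^N$ with $M(\omega)\cdot v_\omega=0$.
\end{enumerate}
Then
\begin{equation}\label{ineq}
\max_{\omega\in\Omega}\Nm{y_\omega v_\omega}\geq
C^{-b/m}\min_{\omega\in\Omega}\Bigl(1-\frac1\omega\Bigr)^{b}\omega^{-(N-1)m}.
\end{equation}
\end{theorem}

\subsubsection{About Theorem~\ref{pell}}
The bound is uniform in $A$, and it remains nontrivial until $A$ is a small multiple of $(\log X/\log\log X)^{1/2}$. It establishes the density zero consequence of Hooley's conjecture for all exponents. It does not give the conjectured asymptotic formula, nor the exponent $1/2$ in it.

\subsubsection{About Theorem~\ref{roots}}\label{aboutroots}
Consider the unimodular lattice $\{(q\sqrt D-p,q):p,q\in\Z\}$. For $D\notin\cE$, its image under $\diag(e^\tau,e^{-\tau})$ has no nonzero vector shorter than $H^{-\delta/2}$ during the whole interval $0\leq\tau\leq A\log H$. For large $A$ the flow separates neighbouring values of $D$ early in this interval. One therefore cannot argue by comparison with a translated arc of horocycle.

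The role of the digits is the following. With $d$ digits, the base has size about $T=H^{1/d}$. We shall apply Theorem~\ref{linear} with $b=O(Ad)$ and $C=T^{O(A)}$. For $m$ of order $A\sqrt d$, the right side of \eqref{ineq} is then $T^{-O(A\sqrt d)}$. An approximation \eqref{approx} provides a vector contracted by about $T^{-\delta d/2}$. These two sizes are incompatible once $\sqrt d$ is a large multiple of $A/\delta$.

Turning an integer into a polynomial through its digits is an old device, familiar from the number field sieve \cite{BLP}. Auxiliary polynomials go back to Thue. The polynomial identities of Halberstam and Roth \cite{HR} and the determinant method of Bombieri and Pila \cite{BP} use them to bound the number of solutions in a short interval or on a short arc. Here they are used along curves of large degree.

\subsubsection{About Theorem~\ref{linear}}
The bound \eqref{ineq} resembles the inequality $\sup_{\omega\in\Omega}\Nm{y\omega v}\geq c\Nm v$ of \cite[Theorem~1.1]{RS}, and the proofs have two similar steps. The first is to work in a finite dimensional space of functions of $\omega$, and to extract an explicit constant from the evaluation of these functions on a finite set $\Omega$. The second is to project a positive definite operator onto a centralizer, and to bound the projection from below by the convexity of the exponential. In our case the centralizer is that of the torus which rescales the vectors $v_\omega$ independently of one another, and the resulting bound is Fischer's classical determinant inequality.

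The theorem of \cite{RS} itself does not apply, since it concerns a single vector $v$. The additional ingredient here is integrality: the polynomial vectors that interpolate the lines $\Q v_\omega$ form a lattice, whose covolume we estimate in two ways.

\subsection{Regulators and class numbers}
Letting $A$ grow with $X$ gives the following.

\begin{corollary}\label{regulator}
Let $B>0$ and $c=10^{-3}(B+4)^{-1/2}$. For $X$ large enough in terms of $B$, all but at most $X/(\log X)^B$ of the $D\leq X$ satisfy
\[
\log\eps_D\geq c\,\frac{(\log X)^{3/2}}{(\log\log X)^{1/2}}.
\]
With $c/6$ in place of $c$, the same lower bound holds for the regulators of all but at most $X/(\log X)^B$ of the real quadratic fields of discriminant at most $X$.
\end{corollary}

Taking $B=2$, we see that these bounds also hold for almost all prime values of $D$.

By a \emph{discriminant} we mean a positive non-square integer $\Delta\equiv0,1\bmod 4$. Let $h(\Delta)$ be the number of proper equivalence classes of primitive binary quadratic forms of discriminant $\Delta$. Let $\eta_\Delta=(x+y\sqrt\Delta)/2$ be given by the least positive solution of $x^2-\Delta y^2=4$. Siegel \cite{Siegel} proved that
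\begin{equation}\label{siegel}
\sum_{\Delta\leq X}h(\Delta)\log\eta_\Delta\sim\frac{\pi^2}{18\zeta(3)}X^{3/2}.
\end{equation}
Together with $\eta_\Delta\geq\sqrt\Delta$, this gives $\sum_{\Delta\leq X} h(\Delta)\ll X^{3/2}/\log X$. The problem of estimating this last sum goes back to Gauss, and Hooley's conjectures \cite{Hooley} predict the order $X(\log X)^2$. To our knowledge the order of magnitude of the upper bound had not been lowered.

\begin{corollary}\label{classnumber}
For large $X$,
\[
\sum_{\Delta\leq X}h(\Delta)\ll\frac{X^{3/2}(\log\log X)^{1/2}}{(\log X)^{3/2}}.
\]
\end{corollary}

\section{Preliminaries}

We collect here the standard facts on lattices and polynomials that will be used, and an identity for quadratic irrationals.

\subsection{Lattices}
The \emph{covolume} of a subgroup $\Lambda$ of $\Z^n$ is the square root of the Gram determinant of a basis. It equals the norm of the vector of maximal minors of that basis.

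\subsubsection{}\label{integral}
These minors are integers, so $\covol\Lambda\geq1$.

\subsubsection{}\label{image}
Let $\Lambda$ have rank $\ell$, and let $w:\Lambda\to\Z^{n'}$ be an injective homomorphism whose extension to $\Lambda\otimes\R$ has operator norm at most $\kappa$. Then $\covol w(\Lambda)\leq\kappa^\ell\covol\Lambda$.

\subsubsection{}\label{duality}
Let $\Lambda^\perp$ be the group of vectors of $\Z^n$ orthogonal to $\Lambda$. If $\Z^n/\Lambda$ is torsion free, the vectors of maximal minors of $\Lambda$ and $\Lambda^\perp$ are both primitive, and they correspond under the Hodge star. Complementary minors therefore agree up to sign. For arbitrary $\Lambda$ it follows that $\covol\Lambda^\perp\leq\covol\Lambda$.

\subsection{Polynomials}

\subsubsection{}\label{parseval}
A polynomial, or a tuple of polynomials, is identified with its vector of coefficients. By Parseval's formula, the norm of this vector is the $L^2$ norm on the unit circle, for the invariant probability measure.

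\subsubsection{}\label{zeros}
Let $G$ be a nonzero real polynomial of total degree at most $g$. Let each of its variables range independently over a finite set of at least $J$ integers. Then $G$ vanishes on a proportion at most $g/J$ of the resulting points (the Schwartz--Zippel lemma \cite{Schwartz}).

\subsection{A recurrence}
Define $F_j\in\Z[x,y]$ by
\[
F_{-1}=0,\qquad F_0=1,\qquad F_j=2xF_{j-1}+yF_{j-2}\quad(j\geq1).
\]
The total degree of $F_j$ is at most $j$.

\subsubsection{}\label{size}
If $B\geq1$, $|x|\leq B$ and $|y|\leq 2B$, then $|F_j(x,y)|\leq(3B)^j$ for $j\geq0$. This follows by induction from $6B^2+2B\leq9B^2$.

\subsubsection{}
Let $x,y,\theta$ be elements of a commutative ring with $\theta^2+2x\theta=y$. Then for $j\geq0$,
\begin{equation}\label{identity}
\theta F_j(x,y)-yF_{j-1}(x,y)=(-1)^j\theta^{j+1}.
\end{equation}
Indeed this is clear for $j=0$, and for $j\geq1$ the left side equals
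\[
(2x\theta-y)F_{j-1}+y\theta F_{j-2}=-\theta\,(\theta F_{j-1}-yF_{j-2}).
\]

\section{Effective statements}\label{effective}

Let $\Omega$ be a finite set and $W=\bigoplus_{\omega\in\Omega}W_\omega$ an orthogonal sum of euclidean spaces. The torus $(\R^\times)^\Omega$ acts on $W$ by scalars on each summand. Its centralizer $\z$ in $\operatorname{End}(W)$ consists of the block diagonal endomorphisms. The orthogonal projection $\pi_\z$ onto $\z$, for the trace form, erases the off-diagonal blocks. The following is Fischer's inequality, and we prove it by the argument of \cite[\S3]{RS}.

\begin{proposition}\label{convex}
For a self-adjoint endomorphism $S$ of $W$, one has
\[
\det\pi_\z(\exp S)\geq\det\exp S.
\]
\end{proposition}
\begin{proof}
The endomorphism $\pi_\z(\exp S)$ is self-adjoint and block diagonal. It therefore has an orthonormal eigenbasis $(f_j)$, each member of which lies in some $W_\omega$. The eigenvalue attached to $f_j$ is $\langle\exp(S)f_j,f_j\rangle$. Expanding $f_j$ in an orthonormal eigenbasis of $S$ and using the convexity of the exponential, we get
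\[
\langle\exp(S)f_j,f_j\rangle\geq\exp\langle Sf_j,f_j\rangle.
\]
The product of the right sides over $j$ is $\exp\Tr S=\det\exp S$.
\end{proof}

\begin{corollary}\label{fischer}
If $(\Lambda_\omega)_{\omega\in\Omega}$ are subgroups of $\Z^n$ whose sum $\Lambda$ is direct, then $\covol\Lambda\leq\prod_\omega\covol\Lambda_\omega$.
\end{corollary}
\begin{proof}
Form a basis of $\Lambda$ from bases of the $\Lambda_\omega$, and take its Gram matrix for $\exp S$.
\end{proof}

\subsection{Application}
Let $N$, $b_i$, $b$, $y_\omega$ and $\Omega$ be as in Theorem~\ref{linear}. Our space of functions is
\[
E=\{u\in\Z[t]^N:\deg u_i<b_i\text{ for all }i\}\simeq\Z^b.
\]
Write $\mathrm{ev}_\omega:E\to\Z^N$ for evaluation at $\omega$, and $\mathrm{ev}_\omega^*:\Z^N\to E$ for its transpose.

\begin{proposition}\label{interpolation}
For each $\omega\in\Omega$, let $v_\omega\in\Z^N$ be nonzero. Then the group
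\[
L=\{u\in E:u(\omega)\in\Q v_\omega\text{ for all }\omega\in\Omega\}
\]
has rank $\ell=b-(N-1)m$, and
\begin{equation}\label{upper}
\covol L\leq\prod_{\omega\in\Omega}\omega^b\Nm{y_\omega v_\omega}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that each $v_\omega$ is primitive. Put $\Lambda_\omega=\mathrm{ev}_\omega^*((\Z v_\omega)^\perp)$ and $\Lambda=\sum_\omega\Lambda_\omega$, so that $L=\Lambda^\perp$. Since $m\leq b_i$ for all $i$, Lagrange interpolation shows that the joint evaluation map $E\otimes\Q\to(\Q^N)^\Omega$ is surjective. Its transpose is thus injective. Hence each $\Lambda_\omega$ has rank $N-1$, their sum is direct, and $L$ has rank $\ell$.

The images under $\mathrm{ev}_\omega^*$ of the standard basis vectors of $\Z^N$ are pairwise orthogonal. The $i$th of them has norm
\[
\rho_i=\Bigl(\sum_{0\leq j<b_i}\omega^{2j}\Bigr)^{1/2}\leq\omega^{b_i}.
\]
By \ref{duality}, the maximal minor of $(\Z v_\omega)^\perp$ which omits the $i$th coordinate is, up to sign, the $i$th coordinate $v_{\omega,i}$ of $v_\omega$. Therefore
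\[
(\covol\Lambda_\omega)^2=\sum_iv_{\omega,i}^2\prod_{j\neq i}\rho_j^2\leq\omega^{2b}\Nm{y_\omega v_\omega}^2.
\]
Finally $\covol L\leq\covol\Lambda\leq\prod_\omega\covol\Lambda_\omega$, by \ref{duality} and Corollary~\ref{fischer}.
\end{proof}

\section{Proof of Theorem~\ref{linear}}

Let $L$ be the group of Proposition~\ref{interpolation}. Its rank satisfies $1\leq\ell\leq b$. We use condition $(*)$ to bound its covolume from below.

\begin{proof}
Put $\Pi(t)=\prod_{\omega\in\Omega}(t-\omega)$. For $u\in L$, the polynomial $M\cdot u=\sum_iM_iu_i$ vanishes on $\Omega$, by (iii). As $\Pi$ is monic, we can write
\[
M\cdot u=\Pi\,w(u)\quad\text{with}\quad w(u)\in\Z[t].
\]
The map $w:L\to\Z[t]$ is a homomorphism, and it is injective by $(*)$. For $|z|=1$ we have $|\Pi(z)|\geq\prod_\omega(\omega-1)$. So for $u\in L\otimes\R$ and $|z|=1$,
\[
|w(u)(z)|\leq\kappa\Nm{u(z)},\quad\text{where}\quad\kappa=C\prod_{\omega\in\Omega}(\omega-1)^{-1}.
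\]
By \ref{parseval}, the operator norm of $w$ is at most $\kappa$. From \ref{integral} and \ref{image} we get
\[
1\leq\covol w(L)\leq\kappa^\ell\covol L.
\]
Combining this with \eqref{upper} gives
\[
\prod_{\omega\in\Omega}\Nm{y_\omega v_\omega}
\geq C^{-\ell}\prod_{\omega\in\Omega}\Bigl(1-\frac1\omega\Bigr)^\ell\omega^{\ell-b}
\geq C^{-b}\prod_{\omega\in\Omega}\Bigl(1-\frac1\omega\Bigr)^b\omega^{-(N-1)m}.
\]
Taking $m$th roots yields \eqref{ineq}.
\end{proof}

\section{Proof of Theorem~\ref{roots}}

We follow the plan of \ref{aboutroots}. Put
\[
k=\lceil4A\rceil,\qquad\nu=\lceil24k/\delta\rceil,\qquad d=\nu^2,\qquad m=k\nu,\qquad T=H^{1/(d+2)}.
\]
Then $4\leq k\leq5A$ and $24k\leq\nu\leq121A/\delta$. In particular $d+2\leq K$, and
\begin{equation}\label{gain}
\delta(d+2)/2>12m.
\end{equation}
It is enough to prove that
\begin{equation}\label{goal}
\#\cE\leq d^4H^2/T.
\end{equation}
This is trivial if $T<d^4$, so we assume from now on that $T\geq d^4$.

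\subsection{The contracted vectors}\label{vectors}
Let $D\in\cE$. Write
\[
n=\lfloor\sqrt D\rfloor,\qquad a=D-n^2,\qquad\theta=\sqrt D-n.
\]
Then $1\leq n\leq H$, $1\leq a\leq2H$, $0<\theta<1$ and $\theta^2+2n\theta=a$. We call $(n,a)$ the \emph{coordinates} of $D$. They determine $D$.

Fix a solution of \eqref{approx}, and replace $p$ by $p-nq$. We then have $q|q\theta-p|\leq H^{-\delta}$, and so $|p|\leq2q$. Let $s=s(D)$ be the least integer with $T^s\geq qH^{\delta/2}$. Then
\begin{equation}\label{pq}
q\leq T^sH^{-\delta/2},\qquad|q\theta-p|\leq T^{1-s}H^{-\delta/2}.
\end{equation}
We have $\delta(d+2)/2\leq s\leq(A+\frac12)(d+2)+1\leq2Ad$. In view of \eqref{gain},
\begin{equation}\label{srange}
m\leq s\leq kd/2.
\end{equation}
For an integer $s$ in this range, let $\cE_s=\{D\in\cE:s(D)=s\}$. We fix $s$, and we take in Theorem~\ref{linear}
\[
N=3,\qquad(b_1,b_2,b_3)=(s,s,kd-s),\qquad b=kd+s\leq3kd/2.
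\]
To $D\in\cE_s$ we attach the nonzero integral vector
\begin{equation}\label{vD}
v(D)=(p,q,r),\quad\text{where}\quad r=pF_k(n,a)-qaF_{k-1}(n,a).
\end{equation}

\begin{lemma}\label{contracted}
For $D\in\cE_s$ and $\omega\geq T$, one has $\Nm{y_\omega v(D)}<T^{-9m}$.
\end{lemma}
\begin{proof}
By \eqref{identity},
\[
r=(p-q\theta)F_k(n,a)+(-1)^kq\theta^{k+1}.
\]
By \ref{size}, $|F_k(n,a)|\leq(3H)^k=3^kT^{kd+2k}$. Using \eqref{pq} and $s\leq kd-s$, we obtain
\[
|r|\leq(3^kT^{2k+1}+1)\,T^{kd-s}H^{-\delta/2}.
\]
Also $|p|+q\leq3T^sH^{-\delta/2}$. Since $T\geq9$ and $k\geq4$, it follows that
\[
\Nm{y_\omega v(D)}\leq(3^kT^{2k+1}+4)H^{-\delta/2}\leq T^{3k}H^{-\delta/2}.
\]
Now $k\leq m$, and $H^{-\delta/2}<T^{-12m}$ by \eqref{gain}.
\end{proof}

\subsection{The curves}
Let $J=\lfloor T^2\rfloor$. Let $\cP$ be the set of polynomials $c_0+c_1t+\dots+c_dt^d\in\Z[t]$ with
\[
0\leq c_j<J\quad(0\leq j<d),\qquad-J<c_d\leq3J.
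\]
Let $I$ be the set of integers in $[T,T+T/d]$. Then
\[
\#\cP=4J^{d+1},\qquad\#I\geq T/(2d).
\]
The digits $c_j$ are allowed to be much larger than the base. This ensures that every integer in our range has many representations, in each of the bases $\omega\in I$.

\begin{lemma}\label{digits}
Let $\omega\in I$ and let $x$ be an integer with $0\leq x\leq2H$. Then at least $\#\cP/(22H)$ polynomials $P\in\cP$ satisfy $P(\omega)=x$.
\end{lemma}
\begin{proof}
Put $x_0=x$. For $j=0,\dots,d-1$ in turn, choose $c_j\in[0,J)$ congruent to $x_j$ modulo $\omega$, and put $x_{j+1}=(x_j-c_j)/\omega$. There are at least $\lfloor J/\omega\rfloor$ choices at each step. Put $c_d=x_d$. Then $x=\sum_jc_j\omega^j$, and
\[
-J\leq-\frac J{\omega-1}<x\omega^{-d}-\sum_{j<d}c_j\omega^{j-d}=c_d\leq\frac{2H}{T^d}=2T^2\leq3J.
\]
So the resulting polynomial belongs to $\cP$. We have $d\omega/J\leq4d/T\leq1/2$ and $\omega^d\leq eT^d$. The number of polynomials obtained is therefore at least
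\[
\Bigl(\frac J\omega\Bigr)^d\Bigl(1-\frac\omega J\Bigr)^d\geq\frac{J^d}{2eT^d}=\frac{\#\cP}{8eJT^d}\geq\frac{\#\cP}{22H}.\qedhere
\]
\end{proof}

To a pair of polynomials $(P,Q)$ we attach the vector
\[
M_{P,Q}=\bigl(F_k(P,Q),\,-QF_{k-1}(P,Q),\,-1\bigr).
\]
We call $(P,Q)\in\cP^2$ \emph{generic} if $M_{P,Q}$ satisfies condition $(*)$, for the $b_i$ chosen above. We call a triple $(P,Q,\omega)\in\cP^2\times I$ \emph{exceptional} if $(P(\omega),Q(\omega))$ are the coordinates of an element of $\cE_s$.

\begin{proposition}\label{few}
If $(P,Q)$ is generic, then $(P,Q,\omega)$ is exceptional for fewer than $m$ values of $\omega\in I$.
\end{proposition}
\begin{proof}
Suppose that $\Omega\subset I$ is a set of $m$ such values. For $\omega\in\Omega$, let $D_\omega\in\cE_s$ have coordinates $(P(\omega),Q(\omega))$, and put $v_\omega=v(D_\omega)$. Then $M_{P,Q}(\omega)\cdot v_\omega=0$ by \eqref{vD}, and $m\leq\min_ib_i$ by \eqref{srange}.

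On the unit circle, $|P|$ and $|Q|$ are at most $(d+3)J\leq T^3/3$. By \ref{size}, each entry of $M_{P,Q}$ has modulus at most $T^{3k}$ there. So Theorem~\ref{linear} applies with $C=T^{4k}$.

We estimate the right side of \eqref{ineq}. Since $m^2=k^2d$ and $b\leq3kd/2$, we have $C^{b/m}\leq T^{6m}$. For $\omega\in I$ we have $(1-1/\omega)^b\geq1-b/T\geq1/2$ and $\omega\leq2T$. Hence
\[
\max_{\omega\in\Omega}\Nm{y_\omega v_\omega}\geq\tfrac12\,T^{-6m}(2T)^{-2m}\geq T^{-9m}.
\]
This contradicts Lemma~\ref{contracted}.
\end{proof}

\subsection{The count}
We count the exceptional triples in two ways. By Lemma~\ref{digits}, applied to both coordinates of each $D\in\cE_s$, their number is at least
\[
\#\cE_s\cdot\#I\cdot\frac{(\#\cP)^2}{(22H)^2}.
\]
By Lemma~\ref{generic} below, the proportion of non-generic pairs in $\cP^2$ is at most $k^2d/J$. Proposition~\ref{few} then shows that the number of exceptional triples is at most
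\[
(\#\cP)^2\Bigl(m+\#I\cdot\frac{k^2d}J\Bigr).
\]
Comparing the two bounds and using $k\leq\nu/24$, we find
\[
\#\cE_s\leq(22H)^2\Bigl(\frac{2dm}T+\frac{k^2d}J\Bigr)\leq(22H)^2\frac{d^2}{6T}\leq\frac{81\,d^2H^2}T.
\]
By \eqref{srange}, there are at most $kd/2\leq\nu d/48$ values of $s$. Summing over them gives $\#\cE\leq2\nu d^3H^2/T$, which implies \eqref{goal}. To finish the proof of Theorem~\ref{roots}, it remains to establish the lemma just used.

\begin{lemma}\label{generic}
The proportion of non-generic pairs in $\cP^2$ is at most $k^2d/J$.
\end{lemma}
\begin{proof}
Let $P,Q$ be real polynomials of degree at most $d$. The map $u\mapsto M_{P,Q}\cdot u$ sends the triples of real polynomials with
\begin{equation}\label{degrees}
\deg u_1<s,\qquad\deg u_2<s,\qquad\deg u_3<kd-s
\end{equation}
to polynomials of degree less than $kd+s$. Both spaces have dimension $kd+s$. The determinant of this map in the monomial bases is a polynomial $G$ in the coefficients of $P$ and $Q$. The $2s$ columns belonging to $u_1$ and $u_2$ have entries of degree at most $k$, and the other columns are constant. So $\deg G\leq2sk\leq k^2d$. A pair in $\cP^2$ at which $G$ does not vanish is generic. By \ref{zeros}, it suffices to find one real pair $(P,Q)$ for which the map is injective.

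We use the positivity of the moment form of a measure, as in the classical theory of orthogonal polynomials. We work in the field $\R((1/t))$, with its usual degree. Let $\sigma$ be the measure $\pi^{-1}\sqrt{1-x^2}\,dx$ on $[-1,1]$. Its Stieltjes transform is
\[
\int\frac{d\sigma(x)}{t-x}=t-\sqrt{t^2-1}.
\]
Put $R(t)=(t+2)^{d-1}$, which is positive on $[-1,1]$, and define
\[
P(t)=tR(t)-\int\frac{R(t)-R(x)}{t-x}\,d\sigma(x),\qquad
\theta(t)=-\int\frac{R(x)\,d\sigma(x)}{t-x}.
\]
Then $P$ is a polynomial of degree $d$, the series $\theta$ has degree $-1$, and $P+\theta=R\sqrt{t^2-1}$. Consequently
\[
Q:=\theta^2+2P\theta=R^2(t^2-1)-P^2
\]
is a polynomial of degree $d-1$. Write $F_j$ for $F_j(P,Q)$. The recurrence shows that $\deg F_j=jd$ for $j\geq0$.

Let $u$ satisfy \eqref{degrees} and $u_1F_k-u_2QF_{k-1}-u_3=0$. By \eqref{identity},
\[
(u_1-u_2\theta)F_k=u_3-(-1)^ku_2\theta^{k+1}.
\]
The right side has degree less than $kd-s$, because $s\leq kd-s$. Hence
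\begin{equation}\label{pade}
\deg(u_1-u_2\theta)<-s.
\end{equation}
For $j\geq0$, the coefficient of $t^{-j-1}$ in $u_1-u_2\theta$ is $\int x^ju_2(x)R(x)\,d\sigma(x)$. By \eqref{pade} it vanishes for $0\leq j<s$. As $\deg u_2<s$, we get $\int u_2^2R\,d\sigma=0$, and so $u_2=0$. Then $u_1=0$ by \eqref{pade}, and finally $u_3=0$.
\end{proof}

\begin{remark}
Some genericity condition is necessary. For $Q=1$ the curve consists of the values $D=n^2+1$, and all of these satisfy $\eps_D<4D$.
\end{remark}

\section{Proof of Theorem~\ref{pell} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{pell}]
Put $H=X^{1/2}$. Suppose that $H<D\leq X$ and that $\eps_D=p+q\sqrt D\leq X^A$. Then $1\leq q\leq H^{2A}$, and
\[
q\,|q\sqrt D-p|=\frac q{p+q\sqrt D}<\frac1{2\sqrt D}\leq H^{-1/2}.
\]
We apply Theorem~\ref{roots} with $2A$ in place of $A$ and with $\delta=1/2$. Its constant is then $K_0=240000A^2$, and $2K_0\leq K$. Adding the values $D\leq H$, the number to be estimated is at most
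\[
H+K_0^4H^{2-1/K_0}\leq2K_0^4X^{1-1/(2K_0)}\leq K^4X^{1-1/K}.\qedhere
\]
\end{proof}

To pass to arbitrary discriminants, we use the inequality
\begin{equation}\label{cube}
\eps_\Delta\leq\eta_\Delta^3.
\end{equation}
To see it, let $\mathcal O$ be the quadratic order of discriminant $\Delta$. The unit group of $\mathcal O/2\mathcal O$ has some order $j\leq3$. Hence $\eta_\Delta^j\in1+2\mathcal O\subset\Z[\sqrt\Delta]$. This element exceeds $1$ and has norm $1$, so it is at least $\eps_\Delta$.

\begin{proof}[Proof of Corollary~\ref{regulator}]
Take $A=c(\log X/\log\log X)^{1/2}$, which is at least $1$ for large $X$. In Theorem~\ref{pell} we then have
\[
K=\frac{\log X}{(B+4)\log\log X},\qquad K^4X^{1-1/K}\leq(\log X)^4\frac{X}{(\log X)^{B+4}}.
\]
This proves the first assertion. The regulator of the field of discriminant $\Delta$ is at least $\frac12\log\eta_\Delta$. By \eqref{cube} it is at least $\frac16\log\eps_\Delta$, and the second assertion follows.
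\end{proof}

\begin{proof}[Proof of Corollary~\ref{classnumber}]
Apply Corollary~\ref{regulator} with $B=2$. By \eqref{cube}, all but $X/(\log X)^2$ of the discriminants $\Delta\leq X$ satisfy
\[
\log\eta_\Delta\gg(\log X)^{3/2}(\log\log X)^{-1/2}.
\]
By \eqref{siegel}, their contribution to the sum is within the stated bound.

For the other discriminants we use Dirichlet's formula $h(\Delta)\log\eta_\Delta=\sqrt\Delta\,L(1,\chi_\Delta)$, where $\chi_\Delta$ is the Kronecker symbol. Since $L(1,\chi_\Delta)\ll\log\Delta$ and $\eta_\Delta\geq\sqrt\Delta$, it gives $h(\Delta)\ll\sqrt\Delta$. These discriminants therefore contribute $O(X^{3/2}/(\log X)^2)$.
\end{proof}

\end{document}
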